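\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,stmaryrd,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{Corollaryx}[Theoremx]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Setting}[Theorem]{Setting}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
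\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\ulim}{ulim}
\DeclareMathOperator{\init}{in}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Ch}{\check{C}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ps}[1]{\llbracket #1 \rrbracket}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{F-injectivity deforms in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

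\begin{abstract}
Schwede and Simpson recently showed that F-injectivity does not deform in general. We prove that it does deform once the characteristic is large in terms of the embedding dimension of the special fiber. That is, for every $n$ there is a number $p_0(n)$ such that a local ring $R$ of characteristic $p>p_0(n)$ is F-injective whenever its quotient by a regular sequence is F-injective of embedding dimension at most $n$. The proof rests on a uniform bound for dualizing complexes. This bound also shows that F-injective rings of fixed embedding dimension and large characteristic have only finitely many Hilbert functions, and that they satisfy the Huneke--Watanabe multiplicity bound.
\end{abstract}

\maketitle

\section{Introduction}

Rings in this paper are commutative with identity. They are Noetherian, apart from ultraproducts and some auxiliary rings built from them. A local ring $(R,\m)$ of characteristic $p>0$ is \emph{F-injective} if the Frobenius map acts injectively on every local cohomology module $H^i_\m(R)$. This class was introduced by Fedder \cite{Fed83}, and it plays the role in positive characteristic that Du Bois singularities play over $\mathbb{C}$ \cite{Sch09}.

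The deformation problem asks whether $R$ is F-injective when $R/(x)$ is, for a nonzerodivisor $x\in\m$. Du Bois singularities do deform \cite{KS16}. For F-injectivity the answer is yes if $R$ is Cohen--Macaulay \cite{Fed83}, if $R/(x)$ is F-split \cite{HMS14}, and more generally if $R/(x)$ is F-full \cite{MQ18}. De Stefani and Ma \cite{DM22} proved it when the modules $H^i_\m(R)$ have F-stable secondary representations, for instance when $R$ is sequentially Cohen--Macaulay. In general the answer is no: Schwede and Simpson \cite{SS26} have given a counterexample in characteristic two.

It remains to understand how widespread this failure is. The closest earlier result is due to Ma, Schwede and Shimomoto \cite[Theorem 5.3]{MSS17}: if $R$ is essentially of finite type over $\mathbb{C}$ and $R/(x)$ has dense F-injective type, then so does $R$. The primes that are discarded there depend on the equations of $R$ and $x$. A given ring of characteristic $p$, however, need not come from characteristic zero, and its equations may have degree far greater than $p$. Our main theorem says that the exceptional primes are controlled by a single invariant of the special fiber.

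\begin{Theoremx}[Theorem \ref{thm:deform}]\label{thmA}
For every $n$ there is a number $p_0(n)$ with the following property. Let $(R,\m)$ be a local ring of characteristic $p>p_0(n)$, and let $x_1,\dots,x_r\in\m$ be a regular sequence. If $R/(x_1,\dots,x_r)$ is F-injective and has embedding dimension at most $n$, then $R$ is F-injective.
\end{Theoremx}

No condition is placed on the residue field, the depth, the local cohomology or the equations of $R$. Some restriction on $p$ is necessary, by \cite{SS26}. The theorem is not a consequence of the F-fullness criterion, because there are F-injective rings of embedding dimension $12$ and arbitrarily large characteristic that are not F-full (Example \ref{ex:notfull}). Our proof is by compactness and gives no explicit value of $p_0(n)$.

We also obtain, in the same range of characteristics, a positive answer to \cite[Question 4.3]{DM22} and the $\m$-adic stability of F-injectivity studied in \cite{DS24}.

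\begin{Corollaryx}[Corollary \ref{cor:stable}]
Let $(R,\m)$ be a local ring of characteristic $p>p_0(n)$, and let $x\in\m$ be a nonzerodivisor such that $R/(x)$ is F-injective of embedding dimension at most $n$. Then no attached prime of any $H^i_\m(R)$ contains $x$, and $R/(x+h)$ is F-injective for all $h$ in a sufficiently high power of $\m$.
\end{Corollaryx}

These results come from a boundedness theorem, which has further consequences. Huneke and Watanabe \cite{HW15} proved that an F-pure ring of dimension $d$ and embedding dimension $n$ has multiplicity at most $\binom nd$, and they raised the question of whether this holds for F-injective rings. It does for generalized Cohen--Macaulay F-injective rings \cite{KZ19}, and the analogous bound holds for Du Bois varieties \cite{Par25}.

\begin{Theoremx}[Theorem \ref{thm:limit} and Corollary \ref{cor:mult}]\label{thmC}
For every $n$ there is a number $p_2(n)$ such that the F-injective local rings of embedding dimension $n$ and characteristic greater than $p_2(n)$ have, all together, only finitely many Hilbert functions. Each such ring $R$ satisfies $e(R)\leq\binom{n}{\dim R}$.
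\end{Theoremx}

Here is the idea of the proof. A failure of deformation produces $x$-torsion in the cohomology of the dualizing complex of $R$. Adjoining an $N$-th root of $x$ keeps the special fiber and makes this torsion arbitrarily long. It is therefore enough to bound the relevant part of the dualizing complex in terms of the embedding dimension, which is Theorem \ref{thm:bound}. If there is no such bound, we blow up the closed point and obtain one-parameter families with torsion of order $\gamma_j\to\infty$, in characteristics $p_j\to\infty$. We pass to a limit in characteristic zero in which everything of order $o(\gamma_j)$ is treated as a unit. In the limit, Hodge theory writes every local cohomology class as a sum of a class that lifts to thickenings and a class of positive degree on some blowup. The torsion pairs to zero with the first kind by a $\cD$-module argument, and with the second kind by F-injectivity. This gives a contradiction.

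Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:char0} contains the arguments in characteristic zero. The uniform bound is proved in Section \ref{sec:bound} and applied in Section \ref{sec:apply}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Frobenius actions and duality}

We write $F$ for the Frobenius action on \v{C}ech complexes and on local cohomology. Following \cite{HMS14,MQ18}, a nonzerodivisor $x\in\m$ is a \emph{surjective element} of $(R,\m)$ if it acts surjectively on every $H^i_\m(R)$. The next lemma is the standard diagram chase; see the proof of \cite[Theorem 3.4]{DM22}.

\begin{Lemma}\label{lem:chase}
Let $x\in\m$ be a nonzerodivisor such that $R/(x)$ is F-injective. If $x$ acts surjectively on $H^{i-1}_\m(R)$, then $x^{p-1}F$, and hence $F$, is injective on $H^i_\m(R)$.
\end{Lemma}

\begin{Notation}\label{not:main}
Let $S=k\ps{z_1,\dots,z_n}$, with maximal ideal $\m$, and let $E_S=H^n_\m(S)$. For a quotient $R=S/I\neq0$, let $P$ be the minimal free resolution of $R$ over $S$, and let $D=\Hom_S(P,S)$. Let $W^c\subseteq Z^c\subseteq D^c$ be the coboundaries and the cocycles, and put
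\[
K^c=Z^c/W^c=\Ext^c_S(R,S),\qquad C^c=D^c/W^c .
\]
There are exact sequences
\begin{equation}\label{eq:KC}
0\to K^c\to C^c\to W^{c+1}\to0,\qquad 0\to W^{c+1}\to D^{c+1}\to C^{c+1}\to0 .
\end{equation}
\end{Notation}

For every $S$-module $M$ we have $H^{n-c}_\m(M)=\Tor^S_c(M,E_S)$. A cycle in $P_c\otimes M$ is the same as a map $C^c\to M$. Thus a class in $H^{n-c}_\m(R)$ is represented by a map $C^c\to E_S$, and the class is zero if and only if the map kills $K^c$.

\begin{Remark}\label{rem:transc}
Replacing $k$ by a purely transcendental extension $k(u)$ replaces $H^i_\m(R)$ by $H^i_\m(R)\otimes_kk(u)$. This preserves the injectivity of $F$, since $F(\sum\eta_\alpha u^\alpha)=\sum F(\eta_\alpha)u^{p\alpha}$.
\end{Remark}

\subsection{Positive \v{C}ech cochains}

Let $g=(g_l)$ be a finite family of elements of a ring $A$, generating an ideal $\fa$. For a set $J$ of indices put $g_J=\prod_{l\in J}g_l$, so that the \v{C}ech complex has terms $\Ch^b(g;A)=\bigoplus_{|J|=b}A_{g_J}$. Suppose that each member of a second family $g'$ is a multiple of a chosen member of $g$. Then there is a \emph{refinement map} $\Ch(g;A)\to\Ch(g';A)$, which is a quasi-isomorphism if the two ideals have the same radical. We suppress refinement maps from the notation. Put
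\[
O_J=\bigcup_{N\geq0}g_J^{-N}\fa^{N|J|}\subseteq A_{g_J}.
\]
Thus $O_\emptyset=A$, and the rings $O_J$ with $J\ne\emptyset$ are the coordinate rings of the intersections of the standard charts of the blowup of $\fa$. For $l\in J$ we have $\fa O_J=g_lO_J$ and $A_{g_J}=O_J[1/g_l]$.

\begin{Definition}
An element $x\in A_{g_J}$ is \emph{positive} if some power of $x$ lies in $\fa O_J$. A cochain is \emph{positive} if all its components are.
\end{Definition}

Equivalently, for every $s$ one has $x^\mu\in\fa^sO_J$ for all $\mu\gg0$. It follows that the positive cochains form a subcomplex $\Ch_+(g;A)$. The following is a filtered form of the observation of Hochster and Roberts \cite{HR76} that Frobenius is nilpotent on local cohomology in positive degrees.

\begin{Lemma}\label{lem:positive}
If $A$ has characteristic $p>0$, then the class of a positive cocycle is killed by a power of $F$.
\end{Lemma}

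\begin{proof}
The subcomplex $\bigoplus_J\fa^sO_J$ is the degree $s$ part of the \v{C}ech complex of the Rees algebra of $\fa$ with respect to its irrelevant ideal. It is therefore exact for $s\gg0$. If $\xi$ is a positive cocycle, then $F^e(\xi)$ lies in this subcomplex for $e\gg0$.
\end{proof}

\subsection{Sizes and limits}

Let $S=k\ps{z_1,\dots,z_n}$, so that $\gr_\m S=k[z]$.

\begin{Definition}
The \emph{size} of a finitely generated $S$-module $M$ is the least $a\geq 0$ such that $\gr_\m M$ has a presentation over $k[z]$ with at most $a$ generators, all of degree $0$, and with relations of degree at most $a$.
\end{Definition}

We use the classical uniform bound for syzygies \cite[Section 1]{vdDS84}. It says that the kernel of a matrix over $k[z]$ is generated in degrees bounded in terms of $n$, the format of the matrix and the degrees of its entries, independently of $k$. Consequently $n$ and $\size(M)$ bound the ranks and degrees in the minimal graded resolution of $G=\gr_\m M$, as well as the multiplicities of the modules $\Ext^i_{k[z]}(G,k[z])$.

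A \emph{weighted complex} is a finite free $S$-complex $Q$ whose basis elements carry weights in $\mathbb{N}$, equal to $0$ on $Q_0$, such that a matrix entry from weight $a$ to weight $a'$ has order at least $a-a'$. The terms of degree $a-a'$ form a graded complex $\gr Q$. If $\gr Q$ is acyclic, then $Q$ is acyclic and $\gr_\m H_0(Q)=H_0(\gr Q)$. Conversely, the minimal graded resolution of $\gr_\m M$ lifts to a weighted resolution of $M$. In particular, $n$ and $\size(M)$ bound the Betti numbers of $M$.

Fix a nonprincipal ultrafilter on $\mathbb{N}$. The expressions ``for almost all $j$'' and ``tends to infinity'' refer to this ultrafilter, and $\ulim$ denotes the ultraproduct. A quantity is \emph{bounded} if it is less than some constant for almost all $j$. Given rings $S_j=k_j\ps{z_1,\dots,z_n}$, put $k_\infty=\ulim k_j$ and $S_\infty=k_\infty\ps{z}$. Taking the ultraproduct of each coefficient gives a ring map $\ulim S_j\to S_\infty$, which we call the \emph{limit}. Free complexes $Q_j$ of bounded length and ranks thus have a limit $Q_\infty$.

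These limits are the cataproducts of Schoutens \cite{Scho10}. They were applied to thresholds in \cite{dFM09,Sat21}, and ultraproducts were applied to F-injectivity in \cite{Yam23}. The next lemma is close to Eisenbud's results on perturbations of complexes \cite{Eis74}.

\begin{Lemma}\label{lem:limit}
Let $M_j$ be finitely generated $S_j$-modules with minimal free resolutions $Q_j$. Then $\size(M_j)$ is bounded if and only if the $Q_j$ have bounded ranks and $Q_\infty$ is acyclic. In this case $M_j$ has the same Hilbert function as $M_\infty:=H_0(Q_\infty)$ for almost all $j$.
\end{Lemma}

\begin{proof}
Any finite free resolution is the direct sum of the minimal one and a split exact complex. So the acyclicity of the limit can be tested on any resolutions of bounded length and ranks.

If the sizes are bounded, take weighted resolutions lifting the minimal graded ones. Their ranks and weights are the same for almost all $j$. In each degree their associated graded complexes are acyclic complexes of vector spaces of fixed dimensions. Hence the associated graded complex of the limit is acyclic. This gives both the acyclicity of the limit and the equality of Hilbert functions.

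Conversely, suppose that $Q_\infty$ is acyclic. After adding a split exact complex and changing bases, it becomes a weighted complex $Q'_\infty$ with $\gr Q'_\infty$ acyclic. Approximate these changes of bases to high order. For almost all $j$ we obtain weighted resolutions $Q'_j$ of $M_j$ such that the complexes $\gr Q'_j$ have limit $\gr Q'_\infty$. By the uniform bound for syzygies, the acyclicity of $\gr Q'_j$ can be tested in a fixed finite range of degrees. So it holds for almost all $j$, and $\size(M_j)$ is bounded.
\end{proof}

\section{Local cohomology in characteristic zero}\label{sec:char0}

In this section $\kappa$ is a field of characteristic zero, $A=\kappa\ps{w_1,\dots,w_m}$, and $\n=(w)$. For a sequence $f=f_1,\dots,f_s$ we write $f^N$ for the sequence $f_1^N,\dots,f_s^N$. We write $\Kos_\bullet(f)$ and $\Kos^\bullet(f)$ for the Koszul complex and its dual.

\subsection{Negligible classes}

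A \emph{cover} is a finite family $g$ of nonzero elements of the form $g_l=w_{i(l)}g'_l$, with $g'_l\in A$, that includes a power of every variable. It comes with a refinement map $\Ch(w;A)\to\Ch(g;A)$.

\begin{Definition}
Let $I\subseteq A$ be an ideal. A class in $H^b_\n(A/I)$ is \emph{negligible} if it is represented by a positive cocycle in $\Ch^b(g;A/I)$ for some cover $g$.
\end{Definition}

\begin{Remark}\label{rem:certificate}
Negligibility has a finite certificate. Let $\eta\in\Ch^b(w;A)$ represent a negligible class modulo $I$. Then there are a cover $g$, generating an ideal $\fa$, a cochain $\omega\in\Ch^{b-1}(g;A)$, and integers $\mu,N\geq1$ such that
\begin{equation}\label{eq:certificate}
(\eta-d\omega)_J=h_J/g_J^N\quad\text{with}\quad h_J^\mu\in\fa^{bN\mu+1}+I\qquad\text{for all }|J|=b .
\end{equation}
We may take $N$ as large as we like. Then $h_J$ is a polynomial expression in the $w_i$, the $g'_l$, and the numerators of $\eta$ and $\omega$. Changing the $g'_l$ and the numerators of $\omega$ by terms of high order affects neither $\fa$ nor \eqref{eq:certificate}. We may therefore assume that all of these lie in $\kappa[w]$.
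\end{Remark}

Our input from Hodge theory is the Ambro--Fujino injectivity theorem \cite{Amb14}, in the relative form \cite[Theorem 6.1]{Fuj17}. We need the following case. Let $Y$ be a smooth variety in characteristic zero, projective over an affine variety. Let $E$ be a reduced simple normal crossing divisor on $Y$, and let $\Delta$ be an effective divisor supported on $E$. Then for all $q$ the map
\begin{equation}\label{eq:AF}
H^q(Y,\omega_Y(E))\to H^q(Y,\omega_Y(E+\Delta))
\end{equation}
is injective. Injectivity theorems for excellent $\mathbb{Q}$-schemes are proved by Murayama \cite{Mur24}. The case we need follows quickly by approximation.

\begin{Lemma}\label{lem:AF}
The map \eqref{eq:AF} is also injective when $Y$ is a regular scheme that is projective and birational over $A$.
\end{Lemma}

\begin{proof}
Suppose that $\alpha\ne0$ is in the kernel. By the theorem on formal functions, $\alpha$ has nonzero restriction to $Y\otimes A/\n^L$ for some $L\geq2$. Embed $Y$ in $\mathbb{P}^r_A$. It is locally defined by $r$ equations, which form a basis of the conormal bundle, and this bundle determines $\omega_Y$ by adjunction. The subscheme $Y$, these equations, this bundle, the line bundles and sections that define the components of $E$, and the class $\alpha$ all descend to a finitely generated $\kappa[w]$-subalgebra $A_0\subseteq A$. Enlarging $A_0$, we may assume that the descended class still lies in the kernel.

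Let $A^h$ be the henselization of $\kappa[w]_{(w)}$. By Artin approximation \cite[Theorem 1.10]{Art69}, there is a $\kappa[w]$-algebra map $A_0\to A^h$ that agrees with the inclusion modulo $\n^L$. Base change gives data $Y',E',\Delta',\alpha'$ over $A^h$ that agree with the original data modulo $\n^L$. At each closed point, the equations of $Y$ and of the components of $E$ through that point are linearly independent in the cotangent space of $\mathbb{P}^r_A$. This condition depends only on the data modulo $\n^2$. Hence $Y'$ is regular, $E'$ has simple normal crossings, and the descended bundle becomes the conormal bundle of $Y'$. So $\alpha'$ is a nonzero element of the kernel of \eqref{eq:AF} for $Y'$. Descending to an \'etale neighborhood of the origin, we contradict the injectivity theorem.
\end{proof}

Let $0\ne I\subseteq\n$ be an ideal. By \cite{Hir64}, there is a log resolution $\pi\colon Y\to\Spec A$ of $I\n$ that is a composite of blowups with regular centers lying over $\VV(I)$. In particular $\RG(Y,\cO_Y)=A$. Let $E$ be the reduced preimage of $\VV(I)$. For varieties, Schwede's criterion \cite[Theorem 4.6]{Sch07} says that $\VV(I)$ is Du Bois if and only if $\cO_{\VV(I)}\to\mathbf{R}\pi_*\cO_E$ is a quasi-isomorphism. Part (1) below is a formal version of the key surjectivity in \cite{KS16} and \cite{MSS17}.

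\begin{Proposition}\label{prop:hodge}
With this notation, the following hold for all $b$.
\begin{enumerate}
\item The map $H^b_\n(A/I^N)\to H^b_\n(\RG(E,\cO_E))$ is surjective for all $N\geq1$.
\item Every class in the kernel of $H^b_\n(A/I)\to H^b_\n(\RG(E,\cO_E))$ is negligible.
\end{enumerate}
\end{Proposition}

\begin{proof}
The scheme $Y$ is the blowup of an ideal whose zero locus lies in $\VV(I)$. Multiplying that ideal by $I$, we find that $Y$ is the blowup of an ideal $\fb$ with $\sqrt\fb=\sqrt I$. It is also the blowup of $\n\fb$.

(1) For $s\gg0$ we have $\RG(Y,\fb^s\cO_Y)=\fb^s\subseteq I^N$. Write $\fb^s\cO_Y=\cO_Y(-E-\Delta)$. By Grothendieck duality and local duality, Lemma \ref{lem:AF} says that $H^i_\n(\fb^s)\to H^i_\n(\RG(Y,\cO_Y(-E)))$ is surjective for all $i$. This map factors through $H^i_\n(I^N)$. Now compare the long exact sequences of the triangles
\[
I^N\to A\to A/I^N\qquad\text{and}\qquad \RG(Y,\cO_Y(-E))\to A\to\RG(E,\cO_E).
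\]

(2) We may assume that $0\leq b<m$. Let $\eta\in\Ch^b(w;A)$ represent a class in the kernel. Then $d\eta$ is a cocycle of $\Ch(w;I)$, and its class dies in $H^{b+1}_\n(\RG(Y,\cO_Y(-E)))$.

Choose nonzero generators $y_l$ of $\fb$, and let $g^0=(w_iy_l)$. The associated rings $O^0_J$, for $J\ne\emptyset$, are charts of $Y$. If $w_iy_l$ belongs to $J$, then $w_i$ generates $\n O^0_J$. Hence $H^\bullet_\n(\RG(Y,\cO_Y(-E)))$ is computed by the complex with terms
\[
\sqrt{\fb O^0_J}\,[1/w_i]\Big/\sqrt{\fb O^0_J}\qquad(J\neq\emptyset),
\]
placed in degree $|J|$. We can therefore write $d\eta=d\theta+\chi$ in $\Ch(g^0;A)$, where $\theta_J\in\sqrt{\fb O^0_J}\,[1/w_i]$ and $\chi_J\in\sqrt{\fb O^0_J}$, and where $\theta=0$ if $b=0$.

For a large integer $\ell$, enlarge $g^0$ to a cover $g^1$ by adding the new members $w_iw_{i'}^\ell$. This cover generates $\fa_1=\n\cdot(\fb+(w^\ell))$. Let $O^1_J$ be the associated rings, and extend $\theta$ by zero to a cochain $\theta^1\in\Ch^b(g^1;A)$. We claim that $d\eta-d\theta^1$ is positive if $\ell\gg0$.

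If $J$ contains no new member, then the $J$-component is $\chi_J$. This is positive because $\fb\subseteq\sqrt{\fa_1}$. Suppose that $J$ contains a new member $w_iw_{i'}^\ell$. Then $\n O^1_J=w_iO^1_J$ and $\fb\subseteq w_i^\ell O^1_J$. The $J$-component is a signed sum of components $x$ of $d\eta$ and of $\theta$. Each of these satisfies $x^\mu\in w_i^{-L}\fb O^1_J$, with $\mu$ and $L$ independent of $\ell$. So each is positive when $\ell>L$, and the claim follows.

The ideal $\fa_1$ is $\n$-primary, so it is extended from $\kappa[w]$. Choose an $\n$-primary ideal $\fc$ such that the blowup $Y_2$ of $\fa_1\fc$ is a log resolution, and let $E_2$ be its reduced closed fiber. Choose nonzero generators of $\fc$ that include a power of each variable. Their products with the members of $g^1$ form a cover $g^2$, and refinement to $g^2$ preserves positivity. Since $Y_2$ is normal, $\Ch_+(g^2;A)$ is the \v{C}ech complex of $\cO_{Y_2}(-E_2)$, augmented by $\n$. Schwede's criterion, applied to the origin, gives $\RG(Y_2,\cO_{Y_2}(-E_2))=\n$. So $\Ch_+(g^2;A)$ is exact.

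It follows that $d(\eta-\theta^1)=d\psi$ for a positive cochain $\psi$. Since $b<m$, the cocycle $\eta-\theta^1-\psi$ is a coboundary. Finally, $\theta^1$ vanishes modulo $I$, because each of its nonzero components lies in a localization of $A$ in which some $y_l\in\sqrt I$ is a unit. Hence $\psi$ represents the class of $\eta$.
\end{proof}

\begin{Corollary}\label{cor:decompose}
Let $I=(f_1,\dots,f_s)$ be any ideal of $A$, and let $N\geq1$. Every class in $H^b_\n(A/I)$ is the sum of a negligible class and a class in the image of $H^b_\n(\Kos_\bullet(f^N))$.
\end{Corollary}

\begin{proof}
This is clear if $I=0$ or $I=A$. In general, the higher homology of the inverse system $\{\Kos_\bullet(f^N)\}_N$ is pro-zero. So for $N'\gg0$ the projection $A/I^{N'}\to A/I$ factors through $\Kos_\bullet(f^N)$ in the derived category. Now apply both parts of Proposition \ref{prop:hodge}.
\end{proof}

\subsection{Torsion over a nil thickening}

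The ring $\Lambda$ in the next statement need not be Noetherian, and its maximal ideal need not be nilpotent.

\begin{Proposition}\label{prop:nil}
Let $\Lambda$ be a local $\mathbb{Q}$-algebra with residue field $\kappa$, whose maximal ideal consists of nilpotent elements. Write $h\mapsto\bar h$ for the map $\Lambda\ps{w}\to A$. Let $f=f_1,\dots,f_s$ be elements of $\Lambda\ps{w}$, and let $v\in\Kos^c(f)$ be a cocycle. If $\lambda v$ is a coboundary for some $0\ne\lambda\in\Lambda$, then $\bar v$ maps to zero in $H^c_{(\bar f)}(A)$.
\end{Proposition}

\begin{proof}
Let $M=\Ch^c(\bar f;A)/d\Ch^{c-1}(\bar f;A)$, and write $xe_J$ for the class of $x\in A_{\bar f_J}$. Suppose that the image $v_0=\sum_J\bar v_J\bar f_J^{-1}e_J$ of $\bar v$ in $M$ is nonzero. We first construct a $\kappa$-linear map $\varphi\colon M\to\kappa$ and an integer $\ell$ such that
\begin{equation}\label{eq:growth}
\varphi(v_0)=1,\qquad \varphi\big(\n^{\ell k}\bar f_J^{-k}e_J\big)=0\quad\text{for all }k\geq1\text{ and all }J .
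\end{equation}

Let $\cD=A\langle\partial_1,\dots,\partial_m\rangle$, with its order filtration $\cD_k$. Then $M$ is a $\cD$-module. Nonzero formal power series have Bernstein--Sato polynomials \cite[Chapter 3, \S3]{Bjo79}. So there are $k_0,a\geq1$ such that $\bar f_J^{-k}\in\cD_{ak}\bar f_J^{-k_0}$ for all $k\geq1$ and all $J$ with $\bar f_J\ne0$. Consider the surjection $\cD^r\to M$ given by the elements $\bar f_J^{-k_0}e_J$. Let $\cJ$ be its kernel, and let $\Gamma_k$ be the image of $\cD_k^r$. By the Artin--Rees lemma over the commutative Noetherian ring $\gr\cD$, there is an $h$ such that $\gr\cJ\cap\n^N\gr\cD^r\subseteq\n^{N-h}\gr\cJ$ for all $N\geq h$. It follows that
\begin{equation}\label{eq:AR}
\n^N\Gamma_k\cap\Gamma_{k-1}\subseteq\n^{N-h}\Gamma_{k-1}\qquad(N\geq h,\ k\geq1).
\end{equation}
Indeed, an element of the left side comes from some $\Theta\in\n^N\cD^r_k$ whose symbol of order $k$ lies in $\gr\cJ$. Subtracting an element of $\n^{N-h}(\cJ\cap\cD_k^r)$ moves $\Theta$ into $\n^{N-h}\cD^r_k\cap\cD^r_{k-1}=\n^{N-h}\cD^r_{k-1}$.

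The $A$-module $\Gamma_0$ is finitely generated and contains $v_0$. So we may increase $h$ and assume that $v_0\notin\n^h\Gamma_0$. Then $v_0\notin\sum_{k\geq0}\n^{h(k+1)}\Gamma_k$, because in any such expression for $v_0$ the inclusion \eqref{eq:AR} absorbs the last term into the preceding one. Choose $\varphi$ to vanish on this sum and to satisfy $\varphi(v_0)=1$. Then \eqref{eq:growth} holds with $\ell=h(a+1)$.

The ring $\Lambda$ is henselian and contains $\mathbb{Q}$, so it has a coefficient field. We use it to regard $A$ as a subring of $\Lambda\ps{w}$. For $\beta\in\mathbb{N}^J$, the functional $x\mapsto\varphi(x\bar f^{-\beta}e_J)$ on $A$ kills a power of $\n$. It therefore extends to a $\Lambda$-linear map $\varphi_{J,\beta}\colon\Lambda\ps{w}\to\Lambda$ that kills the same power of $(w)$. Put $u_i=\bar f_i-f_i$. Guided by the expansion $1/f_i=\sum_\alpha u_i^\alpha/\bar f_i^{\alpha+1}$, we define
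\[
\Phi\colon\Kos^c(f)\to\Lambda,\qquad \Phi(x)=\sum_{|J|=c}\ \sum_{\alpha\in\mathbb{N}^J}\varphi_{J,\alpha+\mathbf 1}(u^\alpha x_J),
\]
where $\mathbf 1=(1,\dots,1)$. To see that the sum is finite, write $u_i=u_i'+u_i''$, where $u''_i\in(w)^{2\ell}$ and $u'_i$ is a polynomial with nilpotent coefficients. Choose $e$ with $(u'_1,\dots,u'_s)^e=0$. Then $u^\alpha\in(w)^{2\ell(|\alpha|-e)}$ for $|\alpha|\geq e$, while $\varphi_{J,\alpha+\mathbf 1}$ kills $(w)^{\ell(|\alpha|+1)}$.

The map $\Phi$ kills coboundaries. Indeed, let $|J'|=c-1$, let $J=J'\cup\{i\}$ with $i\notin J'$, and write $\alpha=(\alpha',\alpha_i)$. Since $f_i=\bar f_i-u_i$, for every $x\in\Lambda\ps{w}$ we have a telescoping sum
\[
\sum_{\alpha_i\geq0}\varphi_{J,\alpha+\mathbf 1}(u^\alpha f_ix)=\varphi_{J,(\alpha'+\mathbf 1,0)}(u^{\alpha'}x).
\]
The alternating sum of the right sides over $i\notin J'$ vanishes, because $\varphi$ kills \v{C}ech coboundaries.

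Now $\Phi(v)$ is a unit, since its residue is $\varphi(v_0)=1$. But $\lambda\Phi(v)=\Phi(\lambda v)=0$, a contradiction.
\end{proof}

\section{A uniform bound for dualizing complexes}\label{sec:bound}

This section proves the main technical result.

\begin{Theorem}\label{thm:bound}
For every $n$ there are numbers $p_1(n)$ and $a(n)$ with the following property. Let $R=S/I$ be as in Notation \ref{not:main}, over a field of characteristic greater than $p_1(n)$, and let $c\geq0$. If $F$ is injective on $H^i_\m(R)$ for all $i\leq n-c$, then $\size(C^c)\leq a(n)$.
\end{Theorem}

\subsection{Torsion disappears in the limit}

We work with sequences of objects indexed by $j$, and we usually omit the index.

\begin{Setting}\label{set:family}
Fix integers $n,c,m,\delta\geq0$. For each $j$, let $R=S/I$ be as in Notation \ref{not:main}. Assume that the characteristic tends to infinity, that $D^c$ has bounded rank, and that $F$ is injective on $H^{n-c}_\m(R)$. Let $T$ be a complete discrete valuation ring, and let $t$ be a nonzero element of its maximal ideal. Suppose that $B=T\ps{w_1,\dots,w_m}$ is an $S$-algebra, and put $E_B=H^{m+1}_{(t,w)}(B)$. Assume the following.
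\begin{enumerate}
\item[(a)] $B[1/t]$ is flat over $S$.
\item[(b)] For every $e$, the endomorphism $1\otimes t^\delta$ of $F^e_*S\otimes_SE_B$ factors $F^e_*S$-linearly through the natural map $F^e_*S\otimes_SE_B\to F^e_*B\otimes_BE_B$.
\end{enumerate}
Finally, let $\gamma=\gamma_j$ be positive integers that tend to infinity.
\end{Setting}

Normalize the valuation of $T$ by $\ord t=1$. On the valuation ring $V=\ulim T$, define
\[
\nu(x)=\lim_j\ \ord(x_j)/\gamma_j\in[0,\infty],
\]
the limit being taken along the ultrafilter. Then $\p=\{\nu>0\}$ is a prime ideal. Its complement $\Sigma=\{\nu=0\}$ contains $t$, while $\nu(t^\gamma)=1$. Put
\[
\kappa=V_\p/\p V_\p,\qquad \Lambda=V_\p/t^{2\gamma}V_\p,\qquad A=\kappa\ps{w},\qquad \n=(w)A.
\]
The field $\kappa$ has characteristic zero. The ring $\Lambda$ satisfies the hypotheses of Proposition \ref{prop:nil}, and $t^\gamma\ne0$ in $\Lambda$. We have ring maps
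\[
\ulim B\to V\ps{w}\to\Lambda\ps{w}\to A,
\]
and we write $\bar x$ for the image of $x$ in $A$. A sequence of elements $x_j$ of $B_j$-modules $M_j$ is \emph{small} if there is an $\varepsilon>0$ such that $x_j\in t^{\lceil\varepsilon\gamma_j\rceil}M_j$ for almost all $j$. In a free $T$-module of bounded rank, this means that $x$ vanishes after tensoring with $\kappa$.

\begin{Proposition}\label{prop:key}
In Setting \ref{set:family}, let $v\in D^c\otimes B$ lie in the image of $Z^c\otimes B$. Suppose that $t^\gamma v$ is a coboundary of $D\otimes B$. Then, for every $L$, the image of $v$ in
\[
M_L=\ulim\big(C^c\otimes_SB/(w^L)\big)\otimes_V\kappa
\]
is zero.
\end{Proposition}

\begin{proof}
Put $b=m-c$. Let $\bar I\subseteq A$ be the ideal generated by the image of $\ulim I$. Choose $f_1,\dots,f_s\in\ulim I$ whose images generate $\bar I$. The ideal $\bar I$ also contains the image of $\ulim(IB)$. Indeed, $B/(w)^N$ is a free $T$-module of bounded rank, so the image of $IB$ in it is generated as an ideal by boundedly many elements of $I$. Hence the image of $\ulim(IB)$ lies in $\bigcap_N(\bar I+\n^N)=\bar I$.

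\smallskip
\emph{Step 1: approximate cycles.} Let $\Ch_L\subseteq\Ch(w;B)$ be the subcomplex of fractions $h/w_J^L$. It is the Koszul complex on $w^L$. So $\Ch_L\to(B/(w^L))[-m]$ is a surjective quasi-isomorphism, and it remains one modulo any power of $t$.

Let $Q$ be a finite free $B$-complex with $Q_0=B$. An \emph{approximate cycle} for $Q$ is a sequence $\zeta$ of elements of total cohomological degree $b$ in $\Ch_L\otimes Q$, for some fixed $L$, such that $d\zeta$ is small. Its \emph{head} $\lambda_\zeta\in Q_c\otimes H^m_{(w)}(B)$ is the class of its component in $\Ch_L^m\otimes Q_c$. Its \emph{tail} $\eta_\zeta$ is its component in $\Ch^b_L\otimes Q_0$, which is zero if $b<0$. The approximate cycles form a $V$-module. By the quasi-isomorphism above, any sequence in $Q_c\otimes B/(w^L)$ with small boundary is the head of an approximate cycle.

When $Q=P\otimes B$, the head is a map $D^c\otimes B\to H^m_{(w)}(B)$, and $d\eta_\zeta$ is small modulo $I$. We thus obtain two $V$-linear invariants,
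\[
\langle v,\zeta\rangle=\overline{\lambda_\zeta(v)}\in H^m_\n(A)\qquad\text{and}\qquad[\bar\eta_\zeta]\in H^b_\n(A/\bar I).
\]

Suppose that $v$ is nonzero in $M_L$. The ring $A/(w^L)$ is Artinian and Gorenstein, so there is a homomorphism $M_L\to A/(w^L)$ that does not kill $v$. Since $D^c$ has bounded rank, a multiple of it by an element of $\Sigma$ is induced by maps $\lambda\colon D^c\otimes B\to B/(w^L)$. Then $\lambda(\rho)$ is small for every sequence $\rho\in W^c$. Choosing $\rho_j$ so that $\lambda(\rho_j)$ has a coefficient of least possible order, we see that $\lambda$ has small boundary. So there is an approximate cycle $\zeta$ for $P\otimes B$ with $\langle v,\zeta\rangle\ne0$. We will derive a contradiction.

\smallskip
\emph{Step 2: we may assume that $[\bar\eta_\zeta]$ is negligible.} Choose a chain map $\Kos_\bullet(f)\to P$ over $S$ that is the identity in degree zero. It pulls $v$ back to a cocycle of $\Kos^\bullet(f)\otimes B$ whose product with $t^\gamma$ is a coboundary. Apply Proposition \ref{prop:nil} to the image of this cocycle over $\Lambda\ps{w}$. We find an $N$ such that the pullback of $v$ along $\Kos_\bullet(f^N)\to\Kos_\bullet(f)\to P$ becomes a coboundary in $\Kos^\bullet(\bar f^N)$.

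By Corollary \ref{cor:decompose}, $[\bar\eta_\zeta]$ is the sum of a negligible class and the image of a class in
\[
H^b_\n(\Kos_\bullet(\bar f^N))=H_c\big(\Kos_\bullet(\bar f^N)\otimes H^m_\n(A)\big).
\]
Represent the latter class by a cycle in $\Kos_c(\bar f^N)\otimes A/(w^{L'})$. After multiplying this cycle and $\zeta$ by an element of $\Sigma$, we can lift the cycle to a sequence in $\Kos_c(f^N)\otimes B/(w^{L'})$ with small boundary. That sequence is the head of an approximate cycle for $\Kos_\bullet(f^N)\otimes B$, whose image over $A$ is a true cycle representing the given class. Push it forward to an approximate cycle $\zeta'$ for $P\otimes B$. Then $\langle v,\zeta'\rangle=0$, since this is the pairing of a coboundary with a cycle. Replacing $\zeta$ by $\zeta-\zeta'$, we keep $\langle v,\zeta\rangle\neq0$ and make $[\bar\eta_\zeta]$ negligible.

\smallskip
\emph{Step 3: return to characteristic $p$.} Increase $L$ so that $\zeta\in\Ch_L\otimes_S P$, and write $\eta=\eta_\zeta$. Take a polynomial certificate for $\bar\eta$ as in Remark \ref{rem:certificate}, with $N\geq L$. Multiply $\zeta$, $\omega$, and the members of the cover other than the chosen powers of the variables by suitable elements of $\Sigma$. We can then lift the certificate to polynomials over $T$. This gives a family $g$ in $B$ that refines $w$, and a cochain $\omega\in\Ch^{b-1}(g;B)$. The ideal $\fa=(g)\subseteq (w)$ contains a fixed power of $(w)$. We have $(\eta-d\omega)_J=h_J/g_J^N$, where the elements $\bar h_J$ satisfy \eqref{eq:certificate}.

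Condition \eqref{eq:certificate} involves only a fixed finite jet, so we can clear denominators in it. We obtain $\sigma\in\Sigma$ and $\varepsilon>0$ such that, with $\theta=t^{\lceil\varepsilon\gamma\rceil}$,
\[
d\zeta\in\theta\,(\Ch_L\otimes_S P)\qquad\text{and}\qquad\sigma h_J^\mu\in\fa^{bN\mu+1}+IB+\theta B
\]
for almost all $j$. Put $\tau=t^{\lceil\varepsilon'\gamma\rceil}$ and $g_0=\tau^{2\mu+2}$. Here $\varepsilon'>0$ is chosen so small that $\tau g_0^{(m+1)N\mu+1}$ divides $\theta$ for almost all $j$. Note that $\sigma$ divides $\tau$ for almost all $j$. Fix an index $j$ for which all of this holds.

The complex $\Ch(t,w;B)\otimes_SP$ is the total complex of $\Ch(w;B)\otimes P\to\Ch(w;B[1/t])\otimes P$. Up to sign, the pair $(d\zeta/\tau,\ \zeta/\tau)$ is a cocycle of degree $b+1$ in it. Its class
\[
\xi\in H^{b+1}\big(\Ch(t,w;B)\otimes_SP\big)=\Tor^S_c(R,E_B)
\]
is represented, up to sign, by the map $\lambda_\zeta/\tau\colon C^c\to E_B$. Here we use $E_B=H^m_{(w)}(B)[1/t]/H^m_{(w)}(B)$.

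Consider the image of $\xi$ in $H^{b+1}_{(t,w)}(B/IB)$. Compute this module with the family $(g_0,g)$, which generates $\fa'=\fa+(g_0)$, and subtract the coboundary coming from $\omega/\tau$. The resulting cocycle has components of two kinds.
\begin{itemize}
\item Those that do not involve $g_0$ are multiples of $(\theta/\tau)g_J^{-L}$, with $|J|=b+1$. They are positive because $\theta/\tau\in(\fa')^{(b+1)L+1}$.
\item Those that involve $g_0$ have the form $x=\pm h_J/(\tau g_J^N)$, with $|J|=b$. In $B/IB$ we have $\tau h_J^\mu\in(\fa')^{bN\mu+1}$. Hence $x^\mu\in g_0\tau^{-\mu-1}O_{J\cup\{0\}}=\tau^{\mu+1}O_{J\cup\{0\}}$, and $x^{2\mu}\in g_0O_{J\cup\{0\}}$.
\end{itemize}
So the cocycle is positive. By Lemma \ref{lem:positive}, its class is killed by a power of $F$.

\smallskip
\emph{Step 4: use of F-injectivity.} The Frobenius maps of $R$ and $B$ induce a Frobenius action on $\Tor^S_c(R,E_B)=H^{b+1}_{(t,w)}(R\otimes^{\mathbf L}_SB)$. It is compatible with the map to $H^{b+1}_{(t,w)}(B/IB)$. By (a), the finitely generated $B$-modules $\Tor_i^S(R,B)$ with $i>0$ are killed by a power of $t$. Hence so is the kernel of this map. By Step 3, we conclude that $F^e(t\xi)=t^{p^e}F^e(\xi)=0$ for $e\gg0$.

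Since $F^e_*E_B=F^e_*B\otimes_BE_B$, the action $F^e$ is the composite
\begin{multline*}
\Tor^S_c(R,E_B)\to\Tor^S_c(F^e_*R,E_B)=\Tor_c^{F^e_*S}(F^e_*R,\,F^e_*S\otimes_SE_B)\\
\to\Tor_c^{F^e_*S}(F^e_*R,\,F^e_*B\otimes_BE_B).
\end{multline*}
By (b), $t^{\delta+1}\xi$ therefore maps to zero in $\Tor^S_c(F^e_*R,E_B)$. Let $\varphi\colon E_B\to E_S$ be any $S$-linear map. Then $\varphi_*(t^{\delta+1}\xi)\in H^{n-c}_\m(R)$ is killed by $F^e$, so it is zero. This means that $\varphi\circ(t^{\delta+1}\lambda_\zeta/\tau)$ kills $Z^c$. As $E_S$ is an injective cogenerator, $t^{\delta+1}\lambda_\zeta/\tau$ kills $Z^c$, and hence it kills $v$.

We have shown that $t^{\delta+1}\lambda_\zeta(v)\in\tau H^m_{(w)}(B)$ for almost all $j$. Since $\nu(t)=0$ and $\nu(\tau)>0$, this gives $\langle v,\zeta\rangle=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}

We use descending induction on $c$, starting from $C^c=0$ for $c>n$. Suppose that the required bounds exist for $c+1$ but not for $c$. Then there are rings $R=R_j$ of characteristic $p_j>j$ that satisfy the hypothesis and have $\size(C^c)>j$, while $\size(C^{c+1})$ is bounded. By Remark \ref{rem:transc}, we may assume that the fields $k=k_j$ are infinite. We will construct a counterexample to Proposition \ref{prop:key}. All assertions below are meant for almost all $j$.

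\smallskip
\emph{Step 1: the rank of $D^c$ is bounded.} The first syzygy $W^{c+1}$ of $C^{c+1}$ has boundedly many generators. So $D^c=D'\oplus D''$, where $D'$ has bounded rank and $D''\subseteq Z^c$. A nonzero map $D''\to k\subseteq E_S$, extended by zero, kills $W^c\subseteq\m D^c$ but does not kill $Z^c$. Thus the rank of $D''$ is at most the dimension of the image of $\Tor_c^S(R,k)\to\Tor^S_c(R,E_S)$.

With $i=n-c$, this is the map from the Koszul cohomology $H^i(z;R)$ to $H^i_\m(R)$. Its image consists of the classes of \v{C}ech cocycles of the form $(h_J/z_J)$. If all $h_J$ lie in $\m^{i+1}$, then the cocycle is positive, and its class is zero by Lemma \ref{lem:positive} and the injectivity of $F$. So the image has dimension at most $\binom ni\dim_kS/\m^{i+1}$. From now on we write $D^c=S^r$, with $r$ fixed, and $W=W^c$.

\smallskip
\emph{Step 2: a module on the blowup.} Let $\init(W)\subseteq k[z]^r$ be the module of initial forms, so that $\gr_\m C^c=k[z]^r/\init(W)$. The degreewise ultraproduct of these modules is a graded submodule of $k_\infty[z]^r$. It is generated in degrees at most $a$, for some fixed $a$. Choose $\rho_1,\dots,\rho_s\in W$, of orders $a_l\leq a$, whose initial forms minimally generate the submodule $W'$ generated by $\init(W)_{\leq a}$. Put $G=k[z]^r/W'$. Let $a'\geq a$ be a fixed bound for the degrees in the minimal graded resolution of $G$.

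Since $\size(C^c)\to\infty$, we have $W'\ne\init(W)$. Let $\beta$ be the least degree in which they differ. They agree in any fixed degree for almost all $j$, so $\beta\to\infty$. Choose $\rho\in W$ of order $\beta$ whose initial form is nonzero in $G$. The module $H^0_{(z)}(G)$ vanishes in degrees greater than $a'$. So this initial form remains nonzero in $G[1/t]$ for some variable $t\in\{z_1,\dots,z_n\}$.

Let $O=S[\m/t]$. We write $G_{(t)}$ for the degree zero part of $G[1/t]$, so that $O/tO=k[z]_{(t)}$. Put $\rho'_l=\rho_l/t^{a_l}\in O^r$ and
\[
\cK=O^r\Big/\Big(OW+\sum_lO\rho'_l\Big).
\]
This module has the following properties.
\begin{enumerate}
\item[(i)] $\cK$ is the quotient of $C^c\otimes O$ by a submodule killed by $t^a$.
\item[(ii)] $\cK/t\cK=G_{(t)}$.
\item[(iii)] The $t$-power torsion submodule $U\subseteq\cK$ is nonzero.
\item[(iv)] $(0:_\cK t)\subseteq t^{\beta-a'-1}\cK$.
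\end{enumerate}
Property (i) is clear. Successively cancelling initial forms gives $W\subseteq\sum S\rho_l+\m^\beta S^r$, and (ii) follows. The element $\rho/t^\beta$ is torsion in $\cK$ and is nonzero modulo $t$, which proves (iii).

For (iv), take a minimal homogeneous syzygy of the initial forms of the $\rho_l$, of degree $e\leq a'$. Since $W'$ and $\init(W)$ agree below degree $\beta$, it lifts to elements $y_l\in S$ of order at least $e-a_l$ with $\sum y_l\rho_l\in\m^\beta S^r$. Divide this relation by $t^e$. It follows that every syzygy of the $\rho'_l$ modulo $t$ lifts to a syzygy modulo $t^{\beta-a'}$. Now let $x\in O^r$ with $tx=0$ in $\cK$. Then $tx\equiv\sum u_l\rho'_l$ modulo $t^\beta$, for some $u_l\in O$. Write $u_l=u_l'+tu''_l$, where $(u'_l)$ is a syzygy modulo $t^{\beta-a'}$. Then $x\equiv\sum u''_l\rho'_l$ modulo $t^{\beta-a'-1}$, which proves (iv).

\smallskip
\emph{Step 3: construction of the family.} Let $\q$ be a minimal prime of the support of $U$, and let $B_0$ be the completion of $O_\q$. Since $O/tO$ is regular, we can write $B_0=T_0\ps{w_1,\dots,w_m}$, where $T_0$ is a power series ring in $t$ over a field. We may assume that $m$ is fixed. Put $\cK_0=\cK\otimes B_0$ and $U_0=U\otimes B_0$.

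The module $U_0$ has finite length, and $U_0/tU_0$ embeds in $H^0_\q((G_{(t)})_\q)$. By local duality, the length of the latter equals the length of $\Ext^m_{k[z]}(G,k[z])$ at a homogeneous prime of height $m$. This $\Ext$ module has codimension at least $m$ and bounded multiplicity, so the length is bounded. Therefore
\[
U_0\cong T_0/(t^{e_1})\oplus\dots\oplus T_0/(t^{e_h})
\]
as a $T_0$-module, with $h\geq1$ fixed and all $e_i\geq1$. Put $\gamma=\min e_i$. By (iv) we have $\gamma\geq\beta-a'$, so $\gamma\to\infty$. Since $\cK_0/U_0$ is flat over $T_0$, the module $\cK_0/t^\gamma\cK_0$ is free over $T_0/(t^\gamma)$.

By the Cayley--Hamilton theorem, each $w_i$ satisfies on $U_0$ a monic polynomial $\chi_i\in T_0[X]$ that is congruent to $X^h$ modulo $t$. Let $T$ be the integral closure of $T_0$ in a splitting field of $\prod\chi_i$. The degree of this extension is at most $d=(h!)^m$, which is less than $p_j$. So the extension is separable and tamely ramified, and its discriminant divides $t^d$. Put
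\[
B=B_0\otimes_{T_0}T=T\ps{w},\qquad\cK_B=\cK_0\otimes_{T_0}T,\qquad U_B=U_0\otimes_{T_0}T .
\]

We check the conditions of Setting \ref{set:family}. Condition (a) holds because $O[1/t]=S[1/t]$ and $B$ is flat over $O$. For (b), let $q=p^e$, and identify $F^e_*$ with the extraction of $q$-th roots. The map $S^{1/q}\otimes_SO\to O^{1/q}$ is injective. Its cokernel is generated by monomials in the $(z_i/t)^{1/q}$ with exponents less than $q$, so it is killed by $t^n$. By separability, the map $T_0^{1/q}\otimes_{T_0}T\to T^{1/q}$ is injective, and the trace pairing shows that the discriminant kills its cokernel. By flat base change, $B_0^{1/q}\otimes_{B_0}B\to B^{1/q}$ is injective with cokernel killed by $t^d$. Thus multiplication by $t^n$ on $S^{1/q}\otimes_SO$ factors through $O^{1/q}$, and multiplication by $t^d$ on $B_0^{1/q}\otimes_{B_0}B$ factors through $B^{1/q}$. Tensor these factorizations with $E_B$. Since $E_B$ is a $\q$-power torsion $O_\q$-module, we have $O^{1/q}\otimes_OE_B=B_0^{1/q}\otimes_{B_0}E_B$. So (b) holds with $\delta=n+d$.

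\smallskip
\emph{Step 4: a torsion element that survives.} Form $V$ and $\kappa$ from $T$ and $\gamma$, and put
\[
\mathcal B=(\ulim B)\otimes_V\kappa,\qquad M=(\ulim\cK_B)\otimes_V\kappa .
\]
The $V$-module $\ulim(\cK_B/U_B)$ is torsion-free, hence flat. So $M$ contains $(\ulim U_B)\otimes\kappa\cong\kappa^h$. The elements of $U_B$ killed by $t^\gamma$ span a nonzero subspace of $\kappa^h$, and this subspace is stable under the commuting operators $w_i$. The $\chi_i$ split over $T$, so the subspace contains a common eigenvector. Its eigenvalues are the images of roots $\alpha_i$ of the $\chi_i$, and these roots lie in the maximal ideal of $T$.

Replace the coordinates $w_i$ of $B$ by $w_i-\alpha_i$, and use the new coordinates to define the map $\mathcal B\to A=\kappa\ps{w}$. We then have a sequence $v\in\cK_B$ with $t^\gamma v=0$ whose image in $M$ is nonzero and is killed by $(w)$. We claim that $v$ remains nonzero in $M\otimes_{\mathcal B}A$.

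By (ii), the minimal graded resolution of $G$ gives a free resolution of $\cK_0/t\cK_0$ over $B_0/(t)$. By flatness, it lifts to a free resolution of $\cK_0/t^\gamma\cK_0$ over $B_0/(t^\gamma)$. Extending scalars, we get a free resolution $Q$ of $\cK_B/t^\gamma\cK_B$ over $B/(t^\gamma)$, with bounded ranks. The augmented resolution is split exact over $T/(t^\gamma)$. Hence $\mathcal Q=(\ulim Q)\otimes_V\kappa$ is a finite free resolution of $M$ over $\mathcal B$.

We show that $\mathcal Q\otimes_{\mathcal B}A$ is also acyclic, using the Buchsbaum--Eisenbud criterion \cite{BE73}. Let $\fd_i$ be the ideal of minors of the expected size of the $i$-th differential of $Q$. The corresponding ideal for the resolution of $G$ is generated in bounded degree, and it is either the unit ideal or has height at least $i$. In the second case it contains a regular sequence of $i$ forms of bounded degree, because $k$ is infinite. By B\'ezout's theorem, the complete intersection that they define has multiplicity at most a fixed number $e_0$ at each of its points. Since it is Cohen--Macaulay, we get
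\[
\dim_{T/\m_T}B/\big(\m_TB+\fd_i+(w)^L\big)\leq e_0L^{m-i}\qquad\text{for all }L\geq1 ,
\]
where $\m_T$ is the maximal ideal of $T$. The change of coordinates is harmless here, because it is trivial modulo $\m_T$. By Nakayama's lemma, $B/(t^\gamma B+\fd_i+(w)^L)$ is generated over $T$ by at most $e_0L^{m-i}$ elements. Therefore $\dim_\kappa A/(\bar\fd_i+\n^L)\leq e_0L^{m-i}$ for all $L$. So $\bar\fd_i$ is the unit ideal or has height at least $i$, as required.

The Koszul resolution of $T=B/(w)$ splits over $T$. So the Koszul complex of $w$ resolves $\kappa$ over $\mathcal B$, as it does over $A$. Consequently the submodules killed by $(w)$ in $M$ and in $M\otimes A$ are both naturally identified with $H_m(\mathcal Q\otimes\kappa)$. This proves the claim. By Krull's intersection theorem, $v$ is nonzero in $(M\otimes A)/(w^L)=M/(w^L)M$ for some $L$.

\smallskip
\emph{Step 5: conclusion.} A bounded power of $t$ kills $\Tor^S_1(C^{c+1},B)$. To see this, lift the minimal graded resolution of $\gr_\m C^{c+1}$ to a weighted resolution $Q'$, whose weights are at most a fixed number $a''$. Dividing each basis element by the power of $t$ given by its weight, we obtain a free $O$-complex $\widetilde Q$ with $t^{a''}\widetilde Q\subseteq Q'\otimes O\subseteq\widetilde Q$. Modulo $t$, the complex $\widetilde Q$ is the acyclic complex $(\gr Q')_{(t)}$. So $\widetilde Q\otimes B$ is acyclic, and $t^{a''}$ kills $H_1(Q'\otimes B)$.

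Lift $v$ to $v'\in C^c\otimes B$. By (i), the element $t^av'$ is killed by $t^\gamma$. It therefore maps to zero in the free module $D^{c+1}\otimes B$. By \eqref{eq:KC}, its image in $W^{c+1}\otimes B$ lies in $\Tor^S_1(C^{c+1},B)$, and $t^{a+a''}v'$ comes from $K^c\otimes B$. This element is killed by $t^\gamma$. Since $t$ is a unit in $\kappa$, Step 4 shows that it is nonzero in the module $M_L$ of Proposition \ref{prop:key}. This contradicts that proposition and proves the theorem. \qed

\section{Deformation and boundedness}\label{sec:apply}

\subsection{Results on deformation}

Put $p_0(n)=p_1(n+1)$.

\begin{Theorem}\label{thm:deform}
Let $(R,\m)$ be a local ring of characteristic $p>p_0(n)$. Let $x_1,\dots,x_r\in\m$ be a regular sequence such that $R/(x_1,\dots,x_r)$ is F-injective of embedding dimension at most $n$. Then each $x_i$ is a surjective element of $R/(x_1,\dots,x_{i-1})$, and $R$ is F-injective.
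\end{Theorem}

\begin{proof}
By Lemma \ref{lem:chase}, it suffices to prove the first assertion. Completion affects neither the hypotheses nor the conclusion. So we may write $R=S/I$, where $S=k\ps{X_1,\dots,X_r,z_1,\dots,z_n}$ and $X_i\mapsto x_i$. We use Notation \ref{not:main} for this presentation. We will show that
\begin{equation}\label{eq:goal}
X_1,\dots,X_r\ \text{ is a regular sequence on every nonzero }C^c .
\end{equation}
This suffices. Indeed, all the $C^c$ are then flat over $k\ps{X}$. By \eqref{eq:KC} so are the $K^c$, and the cohomology of $D$ commutes with reduction modulo $X_1,\dots,X_{i-1}$. Since $P/(X_1,\dots,X_{i-1})P$ resolves $R/(x_1,\dots,x_{i-1})$, local duality shows that $x_i$ is a surjective element of this ring.

Suppose first that $r=1$, and write $X=X_1$. We prove \eqref{eq:goal} by descending induction on $c$. For $j\geq1$, let $S_j=k\ps{y,z}$, made into a free $S$-algebra by $X\mapsto y^j$, and let $R_j=R\otimes_SS_j$. Then $y$ is a nonzerodivisor on $R_j$, and $R_j/(y)=R/(x_1)$ is F-injective. The modules of Notation \ref{not:main} for $R_j$ are obtained from those for $R$ by tensoring with $S_j$.

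By induction, $y$ is a nonzerodivisor on $K^{c'}\otimes S_j$ for all $c'>c$. So $y$ acts surjectively on $H^i_\m(R_j)$ for $i<n+1-c$. By Lemma \ref{lem:chase}, $F$ is injective on $H^i_\m(R_j)$ for $i\leq n+1-c$. Theorem \ref{thm:bound} now gives
\[
\size(C^c\otimes S_j)\leq a(n+1)\qquad\text{for all }j .
\]
Let $Q$ be the minimal free resolution of $C^c$ over $S$. By Lemma \ref{lem:limit}, the limit of the complexes $Q\otimes S_j$ is acyclic. The limit of $y^j$ is zero, so this limit is $(Q/XQ)\otimes_{k\ps{z}}k_\infty\ps{y,z}$. By faithful flatness, $Q/XQ$ is acyclic. Hence $X$ is a nonzerodivisor on $C^c$.

Now let $r$ be arbitrary. Let $S'=k(u_1,\dots,u_r)\ps{y,z}$, made into an $S$-algebra by $X_i\mapsto u_iy$. Modulo $y$, the complex $P\otimes S'$ is a flat base change of $P/(X)P$, so it is acyclic. Hence $P\otimes S'$ is the minimal resolution of $R'=R\otimes S'$, and $y$ is a nonzerodivisor on $R'$. The ring $R'/(y)$ is F-injective by Remark \ref{rem:transc}. By the case $r=1$, the element $y$ is a nonzerodivisor on $C'=C^c\otimes S'$.

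Suppose that $\sum_{|\alpha|=s}X^\alpha\xi_\alpha\in(X)^{s+1}C^c$, with $\xi_\alpha\in C^c$. Mapping to $C'$ and cancelling $y^s$, we get $\sum u^\alpha\xi_\alpha=0$ in $C'/yC'$. The $u^\alpha$ are linearly independent over $k$. So every $\xi_\alpha$ lies in $(X)C^c+(z)^LC^c$ for all $L$, and hence in $(X)C^c$. Thus $X_1,\dots,X_r$ is quasi-regular on $C^c$, which gives \eqref{eq:goal}.
\end{proof}

In particular, suppose that $\mathcal X\subseteq\mathbb{P}^n_{\mathcal Y}$ is flat over a regular scheme $\mathcal Y$ of characteristic $p>p_0(n)$. Then $\mathcal X$ is F-injective at every point at which its fiber is F-injective, whatever the degree of the fibers and the dimension of $\mathcal Y$.

\begin{Corollary}\label{cor:stable}
Let $(R,\m)$ be a local ring of characteristic $p>p_0(n)$, and let $x\in\m$ be a nonzerodivisor such that $R/(x)$ is F-injective of embedding dimension at most $n$. Then no attached prime of any $H^i_\m(R)$ contains $x$, and $R/(x+h)$ is F-injective for all $h$ in a sufficiently high power of $\m$.
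\end{Corollary}

\begin{proof}
The first assertion says that $x$ is a surjective element. For the second we argue as in \cite{DS24}. The element $x$ avoids the finitely many associated primes of $R$ and attached primes of the $H^i_\m(R)$. So does $x+h$, for $h$ in a high power of $\m$. Then $H^{i-1}_\m(R/(x+h))$ embeds in $H^i_\m(R)$, and its Frobenius action is the restriction of $(x+h)^{p-1}F$. If $h\in\m^{[p]}$, then $(x+h)^{p-1}F$ agrees with $x^{p-1}F$ on the socle of $H^i_\m(R)$. It is therefore injective, by Lemma \ref{lem:chase}.
\end{proof}

\subsection{Results on Hilbert functions and multiplicities}

Schwede proved that singularities of dense F-injective type are Du Bois \cite{Sch09}. The next theorem is a version of this for rings that need not be reductions of a common ring.

\begin{Theorem}\label{thm:limit}
Let $R_j=k_j\ps{z_1,\dots,z_n}/I_j$ be F-injective local rings whose characteristics tend to infinity. Then $\size(R_j)$ is bounded, and the limit $R_\infty=S_\infty/I_\infty$ has the same Hilbert function as $R_j$ for almost all $j$. Moreover, $R_\infty$ satisfies Schwede's criterion for Du Bois singularities: either $I_\infty=0$, or $R_\infty\to\RG(E,\cO_E)$ is a quasi-isomorphism for $E$ as in Proposition \ref{prop:hodge}.
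\end{Theorem}

\begin{proof}
By Theorem \ref{thm:bound}, all the $C^c$ have bounded size. In particular the complexes $P$ and $D$ have bounded ranks, so they have limits $P_\infty$ and $D_\infty$.

Consider exact sequences $0\to M'\to M\to M''\to0$ in which $M$ and $M''$ have bounded size. Lift $M\to M''$ to the minimal resolutions; the lift is split surjective in degree zero. Applying Lemma \ref{lem:limit} to the mapping cone, we see that $M'$ has bounded size and that $0\to M'_\infty\to M_\infty\to M''_\infty\to0$ is exact. By \eqref{eq:KC}, the modules $K^c$ therefore have bounded size, and $H^c(D_\infty)=K^c_\infty$. This module has the same Hilbert function as $K^c$, so its codimension is at least $c$. The spectral sequence
\[
\Ext^i_{S_\infty}(K^c_\infty,S_\infty)\Longrightarrow H_{c-i}(P_\infty)
\]
now shows that $P_\infty$ is acyclic. By Lemma \ref{lem:limit}, this proves the assertions on sizes and Hilbert functions.

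Assume that $I_\infty\neq0$. A bounded complex with finitely generated cohomology and no local cohomology is exact. So by Proposition \ref{prop:hodge}, it remains to show that every negligible class in $H^{n-c}_\m(R_\infty)$ is zero.

Represent such a class by a cycle $\lambda$ in $(P_\infty)_c\otimes S_\infty/(z^L)$. Being a cycle is a finite system of linear equations, so $\lambda$ is the limit of cycles $\lambda_j$. Extend $\lambda_j$ to a total cycle in $\Ch_L\otimes P_j$, where $\Ch_L\subseteq\Ch(z;S_j)$ is the Koszul complex on $z^L$. Let $\eta_j\in\Ch_L^{n-c}$ be its component in homological degree zero. Then $\eta_j$ and $\lambda_j$ define the same class in $H^{n-c}_\m(R_j)$, and the limit of the $\eta_j$ represents the given class.

A polynomial certificate \eqref{eq:certificate} for this limit involves only a fixed finite jet. It therefore gives a certificate for $\eta_j$, for almost all $j$. By Lemma \ref{lem:positive} and F-injectivity, the class of $\eta_j$ is zero. So $\lambda_j$ kills $K^c$ for almost all $j$. Hence $\lambda$ kills $K^c_\infty=H^c(D_\infty)$, and the given class is zero.
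\end{proof}

\begin{Corollary}\label{cor:mult}
For every $n$ there is a number $p_2(n)$ such that the F-injective local rings $R$ of embedding dimension $n$ and characteristic greater than $p_2(n)$ have only finitely many Hilbert functions. Their completions have bounded Betti numbers over a regular local ring of dimension $n$, and $e(R)\leq\binom n{\dim R}$.
\end{Corollary}

\begin{proof}
We may assume that the rings are complete. By Theorem \ref{thm:limit}, there is no sequence of such rings whose sizes and characteristics both tend to infinity. So the sizes are bounded beyond some characteristic, which gives the first two assertions. For the last one it suffices, for the same reason, to prove $e(R_\infty)\leq\binom nd$ for a limit $R_\infty$ of dimension $d$. For Du Bois varieties this bound is Park's theorem \cite{Par25}. We check it for $R_\infty$ by the usual Brian\c{c}on--Skoda argument; compare \cite{MMRS25}.

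We may assume that $I_\infty\ne0$ and $d\geq1$. Let $y_1,\dots,y_d$ generate a minimal reduction of $\m R_\infty$. With $Y$ and $E$ as in Proposition \ref{prop:hodge}, write $\m\cO_Y=\cO_Y(-H)$ and $E=E'+H_{\mathrm{red}}$. Then $\cO_{E'}(-H)\subseteq\cO_{E'}(-H_{\mathrm{red}})$ is an ideal of $\cO_E$, and the $y_i$ generate it as a line bundle on $E'$. Hence $\Kos_\bullet(y)\otimes\cO_E$ has an exact subcomplex whose $i$-th term is
\[
\cO_{E'}\big(-(d+1-i)H\big)^{\oplus\binom di}.
\]
Every element of $\m^{d+1}$ is a global section of the term with $i=0$. So it vanishes in
\[
\mathbb{H}^0\big(E,\Kos_\bullet(y)\otimes\cO_E\big)=R_\infty/(y),
\]
where the equality comes from Theorem \ref{thm:limit}. The ring $R_\infty/(y)$ has embedding dimension $n-d$. Therefore $e(R_\infty)\leq\operatorname{length}R_\infty/(y)\leq\binom nd$.
\end{proof}

\section{Closing remarks and questions}

Recall that $R$ is F-full if each $H^i_\m(R)$ is generated as an $R$-module by the image of $F$. In view of \cite{MQ18}, one might try to prove Theorem \ref{thmA} by showing that F-injective rings of bounded embedding dimension are F-full in large characteristic. That statement is false.

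\begin{Example}\label{ex:notfull}
Let $p\geq5$ with $p\equiv2\pmod3$, and let $k=\mathbb{F}_p(a_0,\dots,a_4)$. Let $X$ be the smooth plane quartic $y^3=f(x)$, where $f=\sum a_ix^i$. The space $H^1(X,\cO_X)$ has the basis $e_0=y/x$, $e_1=y^2/x$, $e_2=y^2/x^2$. From $y^p=y^2f^{(p-2)/3}$ we see that $F(e_0)$ is a nonzero combination of $e_1$ and $e_2$. From $y^{2p}=yf^{(2p-1)/3}$ we get $F(e_i)=c_ie_0$ for $i=1,2$, where $c_i$ is the coefficient of $x^{ip-1}$ in $f^{(2p-1)/3}$. The $c_i$ are nonzero, nonproportional polynomials of degree less than $p$, so $c_1/c_2\notin k^p$. Thus $F$ is injective on $H^1(X,\cO_X)$, but its image spans only a plane.

Let $R$ be the local ring at the vertex of the cone over $X\times\mathbb{P}^1$, embedded by $\cO_X(2)\boxtimes\cO(1)$. It is normal of dimension $3$ and embedding dimension $12$. By the K\"unneth formula, $H^2_\m(R)=H^1(X,\cO_X)$, so $R$ is not F-full. We also have
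\[
H^3_\m(R)=\bigoplus_{i\leq-2}H^1(X,\cO_X(2i))\otimes H^1(\mathbb{P}^1,\cO(i)).
\]
Frobenius is injective on both factors over $\bar k$. For the first factor this follows from $H^0(X,\omega_X(2ip))=0$. Hence $R$ is F-injective.
\end{Example}

Our arguments use ultraproducts in an essential way, which leaves the following open.

\begin{Question}
Is there an explicit upper bound for the least possible value of $p_0(n)$? How fast does this value grow with $n$?
\end{Question}

Theorem \ref{thm:bound} fails in characteristic two for large $n$, since otherwise the proof of Theorem \ref{thm:deform} would apply to the example of \cite{SS26}. However, that theorem assumes injectivity of $F$ only in a range of degrees, so this failure does not decide the next question.

\begin{Question}
Does Theorem \ref{thmC} hold in every characteristic?
\end{Question}

\end{document}
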